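# CONVERGENCE OF A CELL-CENTERED FINITE VOLUME DISCRETIZATION FOR ELASTICITY WITH COULOMB FRICTION

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study cell-centered finite volume discretizations of three-dimensional linear elasticity with unilateral contact and Coulomb friction on a network of faults. The contact law is imposed face by face, with a normal compliance $\varepsilon\ge0$ that vanishes with the mesh size $h$. We determine which choices of $\varepsilon$ guarantee convergence. If $h/\varepsilon\to0$, the discrete solutions converge in the energy norm, up to subsequences, to solutions of the unregularized problem. This holds on general regular polyhedral meshes and for friction coefficients of any size. If $\varepsilon=O(h)$, and in particular for the exact face-wise law $\varepsilon=0$, there are regular meshes on which discrete solutions converge to a state in which an open fault carries load. The convergence proof combines a pointwise error estimate on the fault, a barrier for the gap, and an integrability estimate for the contact pressure.

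## 1. Introduction

We consider an isotropic, piecewise homogeneous elastic body that is cut by faults:

$$
\begin{aligned}
&\nabla\cdot(\mathbb C\nabla u)+f=0 &&\text{in }\Omega,\\
&u=0 &&\text{on }\Gamma_D,\\
&(\mathbb C\nabla u)n=0&&\text{on }\Gamma_N,\\
&g(u)\ge0,\quad p\ge0,\quad p\,g(u)=0&&\text{on }\Gamma,\\
&|\tau|\le Fp,\quad \tau\cdot s(u)=-Fp\,|s(u)|&&\text{on }\Gamma.
\end{aligned}\tag{1.1}
$$

The set $\Omega\subset\mathbb R^3$ is a union of finitely many disjoint bounded Lipschitz polyhedra, called blocks. Hooke's law is $\mathbb C\nabla u=\mu(\nabla u+\nabla u^T)+\lambda(\nabla\cdot u)\mathrm{Id}$, with $\mu>0$ and $\lambda\ge0$ constant on each block. The block boundaries are divided into polygons, which are clamped ($\Gamma_D$), free ($\Gamma_N$), bonded to another block ($\Gamma_B$), or in potential contact ($\Gamma$). The polygons of $\Gamma$ are taken without their edges. Each is either a fault between two blocks or faces a rigid foundation. Faults may intersect and may end inside the body.

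On $\Gamma$ the normal $n$ points into the side labeled $+$, and $[v]=v^+-v^-$, with $v^-=0$ on a foundation. The traction on the $+$ side is $t=pn+\tau$, with $\tau$ tangential, and the traction on the $-$ side is $-t$. The gap and the slip are

$$g(v)=g_0+[v]\cdot n,\qquad s(v)=\text{tangential part of }[v-u^0].$$

Here $u^0$ is the displacement at the previous time step. The static problem is the case $u^0=0$.

Let $V$ be the space of $v\in H^1(\Omega)^3$ that vanish on $\Gamma_D$ and are continuous across $\Gamma_B$, and put $a(u,v)=\int_\Omega\mathbb C\nabla u:\nabla v$. We assume that $V$ contains no nonzero blockwise rigid motion, so that $a$ is coercive. The data satisfy $f\in L^2(\Omega)^3$, $u^0\in V$ and $g(u^0)\ge0$. The functions $g_0$ and $F$ are Lipschitz on each polygon, with $0<\underline F\le F\le\overline F$. The bound $\overline F$ is arbitrary.

A *solution* of (1.1) is a pair $u\in V$, $t\in L^1_{\rm loc}(\Gamma)^3$ that satisfies the contact conditions almost everywhere, together with

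$$a(u,v)=\int_\Omega f\cdot v+\int_\Gamma t\cdot[v]\tag{1.2}$$

for all bounded $v\in V$ whose jump has compact support in $\Gamma$. Logarithmic cutoffs give Lipschitz functions $0\le\varphi_j\le1$ that vanish near the edges of the polygons, tend to $1$ elsewhere, and satisfy $\|\nabla\varphi_j\|_{L^2}\to0$. The test functions in (1.2) are therefore dense in $V$.

Nordbotten [22] analyzed the multi-point stress approximation (MPSA) for linear elasticity under a local coercivity condition. One of his reasons for using cell-centered methods is that they provide tractions on the grid faces that represent fractures and faults. Berge, Berre, Keilegavlen, Nordbotten and Wohlmuth [4] imposed Coulomb's law on these tractions exactly, while Garipov, Karimi-Fard and Tchelepi [13] used a penalty for a similar model. In both cases convergence is supported by computation. Our aim is to decide when face-wise contact discretizations converge.

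The difficulty lies in the dissipation $\int_\Gamma Fp|s|$. The energy bounds $p$ in $H^{-1/2}$ and $s$ in $H^{1/2}$, so this is a product of two weakly convergent sequences. A set of about $1/h$ faces, each carrying a force of order $h$, has vanishing area and bounded energy, yet supports a finite load. This is the critical scaling of Cioranescu and Murat [6]. If the discrete pressure settles on such a set, the contact law can be lost in the limit.

Problem (1.1) goes back to Duvaut and Lions [10]. The classical three-dimensional theory [19, 11] requires a small friction coefficient. Ballard and Iurlano [2] removed this restriction for the continuous isotropic problem in the plane, using fine properties of the Neumann-to-Dirichlet map. For discretizations, solvability is studied in [14, 5], and Hild and Renard [15] prove an error estimate under small friction and a uniqueness criterion. The recent analyses of polytopal schemes on fracture networks [8, 9] treat Tresca friction, where the threshold is given, and [20] treats a viscoelastic model. Wedged states, which arise for large friction, are known in both discrete and continuous mechanics [18, 3]. We know of no convergence theorem for a discretization of (1.1) without a restriction on $F$.

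We prove two results for a class of conservative cell-centered schemes that exists on every sufficiently fine regular polyhedral mesh.

- **Theorem 5.2.** If $\varepsilon\to0$ and $h/\varepsilon\to0$, displacements, stresses and fault tractions converge along subsequences to a solution of (1.1), for every $F$. Neither existence nor regularity of a solution is assumed.
- **Theorem 6.1.** If $\varepsilon\le Lh$ for some fixed $L$, the conclusion fails for suitable data and meshes. The failure can occur for any $F>0$.

Thus $h/\varepsilon\to0$ is exactly the condition under which a vanishing compliance gives convergence for all data and all schemes in the class.

Sections 2 and 3 introduce the mesh and the scheme. Section 4 contains the local estimates, and section 5 proves convergence. Section 6 constructs the counterexample. Sections 7 and 8 give comments and conclusions.

## 2. Discrete functional framework

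### 2.1. Finite volume mesh

A mesh consists of polyhedral cells $K\in\mathcal T$, each contained in one block, and planar faces $\sigma$. Each face lies inside a block or in one of $\Gamma_D,\Gamma_N,\Gamma_B,\Gamma$. The largest cell diameter is $h$.

A family of meshes is *regular* if each member has a matching tetrahedral submesh whose tetrahedra are uniformly shape regular, with diameters comparable to $h$. Cells are face-connected unions of tetrahedra, and faces are unions of triangles.

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $h$ and $\varepsilon$. Norms without an index are $L^2$ norms, and $\|\cdot\|_\Gamma$ is the norm of $L^2(\Gamma)$. We use $x_\pm=\max(\pm x,0)$.

### 2.2. Discrete variables and reconstruction

Let $\mathcal H_{\mathcal T}$ be the space of cell-wise constant vector fields, and $\mathcal H_\Gamma$ the space of face-wise constant vector fields on $\Gamma$. The averaging operators over cells and over faces of $\Gamma$ are $\Pi$ and $\Pi_\Gamma$.

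**Definition 2.1.** A linear map $R:\mathcal H_{\mathcal T}\to V$ is an *admissible reconstruction* if $\Pi Rv=v$ and the following holds. Each cell $K$ lies in a patch of cells $\omega_K$ of diameter $\lesssim h$, connected through faces outside $\Gamma$, such that:

(a) The restriction of $Rv$ to $K$ depends only on $v|_{\omega_K}$. It equals $v_K$ if $v$ is constant on $\omega_K$, provided the constant is zero when $\omega_K$ has a clamped face.

(b) The projection $I=R\Pi$ satisfies, for all $v\in V$,

$$h^{-1}\|v-Iv\|_{L^2(K)}+\|\nabla(v-Iv)\|_{L^2(K)}\lesssim \operatorname{osc}_K(v):=\min_M\|\nabla v-M\|_{L^2(\omega_K)},\tag{2.1}$$

where $M$ ranges over blockwise constant matrices.

The next construction combines reconstruction from cell values, as in [7], with nodal averaging [17].

**Lemma 2.2.** *Every regular family has admissible reconstructions for small $h$.*

*Proof.* By the cone property of the blocks, each cell $K$ lies in a face-connected patch $\omega_K'$ in its own block, of diameter $\lesssim h$, with four cell centroids that span a tetrahedron of volume $\gtrsim h^3$. Let $\ell_Kv$ be the affine interpolant of $v$ at these centroids. The map $\ell_K\Pi$ reproduces affine functions. By Poincaré's inequality, $v-\ell_K\Pi v$ satisfies the bound (2.1) on $K$ with the patch $\omega_K'$.

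At each vertex $z$ of the submesh, group the adjacent tetrahedra into classes connected through interior or bonded triangles that contain $z$. Assign the value $0$ to a class if it has a clamped triangle containing $z$. Otherwise assign $\ell_Kv(z)$, for one fixed cell $K$ that meets the class. These values define a piecewise affine function $R_0v\in V$. Put

$$Rv=R_0v+\sum_K(v-\Pi R_0v)_K\,b_K,$$

where $b_K$ is a multiple of the quartic bubble of one tetrahedron of $K$, with mean value one over $K$. Let $\omega_K$ be the union of the patches $\omega'_{K'}$ over all cells $K'$ that meet a class of a vertex in $K$.

Then $\Pi Rv=v$, and (a) holds. For $v\in V$, the nodal values of $R_0\Pi v-\ell_K\Pi v$ are bounded by the jumps of the functions $\ell_{K'}\Pi v$ across the connecting triangles and by their traces on clamped triangles. The function $v$ has no such jumps or traces. The trace inequality therefore gives (2.1) for $R_0\Pi$. The bubble term obeys the same bound by scaling. ∎

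Put $E_h(v)^2=\sum_K\operatorname{osc}_K(v)^2$. Then $E_h(v)\lesssim\|\nabla v\|$, and $E_h(v)\to0$ for each $v\in V$ by density of blockwise smooth functions in $H^1(\Omega)$. The trace inequality gives

$$\|[v-Iv]\|_\Gamma\lesssim h^{1/2}E_h(v),\qquad \|[v]-\Pi_\Gamma[v]\|_\Gamma\lesssim h^{1/2}\|v\|_V.\tag{2.2}$$

## 3. The finite volume discretization

### 3.1. Discrete variational problem

Fix an admissible reconstruction and $\varepsilon\ge0$. We seek $u_{\mathcal T}\in\mathcal H_{\mathcal T}$ and $t=pn+\tau\in\mathcal H_\Gamma$ such that $u_h=Ru_{\mathcal T}$ satisfies

$$a(u_h,Rv)=\int_\Omega f\cdot v+\int_\Gamma t\cdot[Rv]\qquad\text{for all }v\in\mathcal H_{\mathcal T}.\tag{3.1}$$

With $g_h=\Pi_\Gamma g(u_h)$, $s_h=\Pi_\Gamma s(u_h)$ and $F_h=\Pi_\Gamma F$, we require on each face of $\Gamma$

$$g_h+\varepsilon p\ge0,\quad p\ge0,\quad p(g_h+\varepsilon p)=0,\qquad |\tau|\le F_hp,\quad \tau\cdot s_h=-F_hp|s_h|.\tag{3.2}$$

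For $\varepsilon=0$ this is the exact face-wise law, of the kind used in [4]. For $\varepsilon>0$ the first three conditions say that $\varepsilon p=(g_h)_-$. The friction law is never regularized. For given $t$, equation (3.1) is a symmetric positive definite system with a local stencil.

### 3.2. Finite volume formulation

We show that (3.1) is a force balance on each cell, by an argument similar to that in [12]. Define provisional face forces $T^0_{K,\sigma}$ as follows. On interior and bonded faces, use the average of the mean stresses in the two adjacent cells. On clamped faces, use the mean stress in $K$. On free faces take $0$, and on faces of $\Gamma$ take $\pm|\sigma|t$. Put

$$L_K(v)=\int_K\mathbb C\nabla u_h:\nabla Rv-\sum_{\sigma\subset\partial K}T^0_{K,\sigma}\cdot\Big(\frac1{|\sigma|}\int_\sigma Rv|_K-v_K\Big).$$

Then (3.1) reads $\sum_KL_K(v)=\sum_Kv_K\cdot\big(\int_Kf+\sum_\sigma T^0_{K,\sigma}\big)$.

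By Definition 2.1(a), $L_K(v)$ is a linear combination of the differences of $v$ across the interior and bonded faces of $\omega_K$ and of its values next to the clamped faces. Choose the combination with the smallest coefficients, and subtract these from the provisional forces. The resulting forces $T_{K,\sigma}$ depend locally on $u_{\mathcal T}$ and $t$, and (3.1) becomes

$$\sum_{\sigma\subset\partial K}T_{K,\sigma}+\int_Kf=0,\qquad T_{K,\sigma}=-T_{K',\sigma}\ \text{ on a common face of $K$ and $K'$}.$$

The forces on $\Gamma$ and $\Gamma_N$ are unchanged. The correction $L_K$ vanishes when the stress is constant on $K$ and agrees with the provisional forces.

### 3.3. Solvability and stability

For any $t\in L^2(\Gamma)^3$ and the corresponding solution of (3.1), define

$$\varrho(v)=a(u_h,v)-\int_\Omega f\cdot v-\int_\Gamma t\cdot[v],\qquad \mathcal N=\|u_h\|_V+\|f\|+h^{1/2}\|t\|_\Gamma .$$

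We have $\varrho(Iv)=\int f\cdot(\Pi Iv-Iv)$. Together with (2.1) and (2.2), this gives

$$|\varrho(Iv)|\lesssim h\|f\|\,\|\nabla v\|,\qquad |\varrho(v)|\lesssim\mathcal N\big(E_h(v)+h\|\nabla v\|\big).\tag{3.3}$$

**Lemma 3.1.** *For $\varepsilon\ge h$, problem (3.1)–(3.2) has a solution, and every solution satisfies*

$$\|u_h\|_V^2+\varepsilon\|t\|_\Gamma^2\lesssim1.\tag{3.4}$$

*Proof.* By (3.2),

$$a(u_h,u_h-u^0)-\int_\Omega f\cdot(u_h-u^0)+\varepsilon\|p\|_\Gamma^2+\int_\Gamma p\big(g(u^0)+F_h|s_h|\big)=\varrho(u_h-u^0).\tag{3.5}$$

Since $Iu_h=u_h$, the right side is $\lesssim\mathcal N$ by (3.3). Coercivity, $|t|\lesssim p$ and Young's inequality give (3.4).

Regard $g_h$ and $s_h$ as affine functions of $t$. For $\kappa\in[0,1]$, map $t$ to the traction with normal part $p'=\kappa(g_h)_-/\varepsilon$ and with tangential part equal to the projection of $\tau-s_h$ onto the disc of radius $F_hp'$. For $\kappa>0$, the fixed points solve the discrete problem with compliance $\varepsilon/\kappa$, so they are bounded uniformly in $\kappa$. For $\kappa=0$ the map is zero. Homotopy invariance of the Brouwer degree gives a fixed point for $\kappa=1$. ∎

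## 4. Local problems, the gap, and the contact pressure

Fix $x_0\in\Gamma$ and coordinates in which $\Gamma$ lies in the plane $x_3=0$ near $x_0$. Choose $r_0$ so that $B(x_0,4r_0)$ meets the boundary of the adjacent blocks only in $\Gamma$. Let $D_r$ be the disc of radius $r$ about $x_0$ in that plane. Let $0\le\zeta\le1$ be a smooth cutoff supported in $B(x_0,4r_0)$ and equal to one on $B(x_0,3r_0)$. Constants in this section may depend on $r_0$.

### 4.1. Half-space problems

We describe the $+$ side; the other side is obtained by reflection. On $H=\{x_3>0\}$, extend the constant coefficients and work in $\dot H^1=\{v\in L^6(H)^3:\nabla v\in L^2\}$, where $a$ is coercive. For a compactly supported traction $\phi\in L^2(\mathbb R^2)^3$, define $S\phi\in\dot H^1$ by $a(S\phi,v)=\int_{\mathbb R^2}\phi\cdot v$.

We use the classical solution of Boussinesq and Cerruti [16, Chapter 3]. The operator $S$ is convolution with a kernel that is homogeneous of degree $-1$ and smooth on $\overline H\setminus\{0\}$. Its tangential Fourier transform gives

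$$\|\nabla S\phi(\cdot,x_3)\|+x_3\|\nabla^2S\phi(\cdot,x_3)\|\lesssim\|\phi\|.\tag{4.1}$$

Let $\Lambda=(-\Delta)^{1/2}$ on $\mathbb R^2$. The normal displacement of the surface is

$$n\cdot S(pn+\tau)=\alpha\Lambda^{-1}p-\beta\Lambda^{-2}\operatorname{div}\tau,\qquad \alpha=\frac{\lambda+2\mu}{2\mu(\lambda+\mu)},\quad\beta=\frac1{2(\lambda+\mu)}.\tag{4.2}$$

The essential feature of (4.2) is that its surface Laplacian is *local* in $\tau$.

For $z\in H^1$ and the cutoff $\zeta$, define $z^\sharp\in\dot H^1$ by

$$a(z^\sharp,v)=\int\zeta f\cdot v+a(\zeta z,v)-a(z,\zeta v).$$

The last two terms equal $\int\mathbb C(z\otimes\nabla\zeta):\nabla v-\mathbb C\nabla z:(v\otimes\nabla\zeta)$. Standard $H^2$ regularity gives

$$\|\nabla z^\sharp\|_{H^1(H)}\lesssim\|z\|_{H^1}+\|f\|.\tag{4.3}$$

In particular $z^\sharp$ is bounded in $C^{1/2}$, and the gradient of its trace is bounded in $L^2(\mathbb R^2)$.

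We now decompose the discrete solution:

$$\zeta u_h=U+e,\qquad U=S(\zeta t)+u_h^\sharp,\qquad a(e,v)=\varrho(\zeta v).\tag{4.4}$$

By (3.3), $\|\nabla e\|+\|\nabla U\|+\|\zeta t\|_{H^{-1/2}}\lesssim\mathcal N$. Where $\zeta=1$, the field $U$ solves the elasticity equations exactly, with load $f$ and traction $t$.

### 4.2. A pointwise error estimate

Define $k_r(z)=(1+|z|^2/r^2)^{-5/4}$ on $\mathbb R^2$. The following lemma uses superapproximation [21] and an iteration over scales in the manner of [1]. It concerns only the linear problem.

**Lemma 4.1.** *Let $t\in L^2(\Gamma)^3$ and let $u_h$ solve (3.1). For every face $\sigma$ that meets $D_{2r_0}$ and every $x\in\sigma$,*

$$\frac1{|\sigma|}\int_\sigma|e|\lesssim\big(k_h*|\zeta t|^2\big)(x)^{1/2}+h^{1/2}\mathcal N .$$

*Proof.* Denote the right side by $hM$. Let $B_r$ be the half-ball of radius $r$ about $x$, and put $E(r)=r^{-3/2}\|\nabla e\|_{L^2(B_r)}$. We consider radii $Ch\le r\le r_0/4$, with $C$ large. For $v$ supported in $B_{2r}$, (3.3) gives

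$$|a(e,Iv)|=|\varrho(Iv)|\lesssim h^{3/2}M\|\nabla v\|.\tag{4.5}$$

*Step 1: approximation of $U$.* We claim that

$$r^{-3}\sum_{K\subset B_r}\operatorname{osc}_K(U)^2\lesssim(h/r)^{1/2}M^2.\tag{4.6}$$

Split $\zeta t$ at distance $4r$ from $x$. For the near part, use the first term of (4.1) on patches within $O(h)$ of the plane, and the second term with Poincaré's inequality on the others. Its contribution is

$$\lesssim r^{-3}h\int_{|z-x|<4r}|\zeta t|^2\lesssim(h/r)^{1/2}M^2.$$

The far part generates second derivatives on $B_{2r}$ that are bounded, by Cauchy–Schwarz, by

$$C\int_{|z-x|>4r}|\zeta t|\,|z-x|^{-3}\lesssim h^{-1}(h/r)^{3/4}M.$$

It therefore contributes $(h/r)^{3/2}M^2$. By (4.3), $u_h^\sharp$ contributes $r^{-3}h^2\mathcal N^2\le(h/r)^3M^2$. This proves (4.6).

*Step 2: a local energy estimate.* Let $c$ be a constant vector, $\bar e=e-c$, and $Y=r^{-5/2}\|\bar e\|_{L^2(B_{2r})}$. Take a cutoff $\eta$ at scale $r$, equal to one on $B_r$ and supported in $B_{3r/2}$. Put $v=\eta^2\bar e$. Then

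$$a(\eta\bar e,\eta\bar e)=a(e,v)+\int\mathbb C(\bar e\otimes\nabla\eta):(\bar e\otimes\nabla\eta).$$

On $\omega_K$, write $v=\eta_K^2(u_h-c-U)+(\eta^2-\eta_K^2)\bar e$, where $\eta_K$ is the value of $\eta$ at a point of $K$. The operator $I$ reproduces $u_h-c$ on $K$. The gradient of the last term has local oscillation bounded by $C(h/r)\|\nabla e\|+C(h/r^2)\|\bar e\|$, with norms over an $O(h)$ neighborhood of $K$. Hence (2.1) and (4.6) give

$$r^{-3/2}\|\nabla(v-Iv)\|\lesssim(h/r)^{1/4}M+(h/r)\big(E(2r)+Y\big).$$

Now use $a(e,v)=a(e,v-Iv)+a(e,Iv)$, (4.5), Korn's inequality and Young's inequality. For $0<\kappa<1$ and $h/r\le\kappa^2$ we obtain

$$E(r)\lesssim Y+\kappa E(2r)+\kappa^{-1}(h/r)^{1/4}M,\tag{4.7}$$

with a constant independent of $\kappa$.

*Step 3: comparison with an exact solution.* Now let $\bar e$ be $e$ minus its mean over $B_r$. Let $\eta$ equal one on $B_{r/2}$ and be supported in $B_{3r/4}$. Write $\eta\bar e=e_1+e_2$, where $e_2\in\dot H^1$ is defined by $a(e_2,v)=a(e,\eta v)$.

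The field $e_1$ solves the homogeneous traction-free equations in $B_{r/2}$. Poincaré's and Sobolev's inequalities give $\|\nabla e_1\|\lesssim r^{3/2}E(r)$. By local regularity, $|\nabla e_1|\lesssim E(r)$ on $B_{r/4}$.

For $\phi\in L^2(B_r)^3$, let $z\in\dot H^1$ solve $a(z,v)=\int\phi\cdot v$. Then $\|\nabla^2(\eta z)\|+r^{-1}\|\nabla(\eta z)\|\lesssim\|\phi\|$ and $\int\phi\cdot e_2=a(e,\eta z)$. Subtracting $I(\eta z)$ and using (4.5), we find

$$\|e_2\|_{L^2(B_r)}\lesssim hr^{3/2}\big(E(r)+(h/r)^{1/2}M\big).$$

*Step 4: iteration.* Let $0<\vartheta\le1/8$. Apply (4.7) at radius $\vartheta r$ with $\kappa=\vartheta^{3/2}$, and bound $Y$ by Step 3 with a suitable $c$. For $r\ge C_\vartheta h$ this gives

$$E(\vartheta r)\le C_0E(r)+C_\vartheta(h/r)^{1/4}M,$$

where $C_0$ does not depend on $\vartheta$. Fix $\vartheta$ with $C_0\vartheta^{1/4}\le1/2$. Since $E(r_0/4)\lesssim\mathcal N\le h^{1/2}M$, iteration yields

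$$E(r)\lesssim(h/r)^{1/4}M\qquad\text{for }h\le r\le r_0/4.\tag{4.8}$$

*Step 5: duality.* Let $Z=S\phi$, where $\phi=|\sigma|^{-1}e/|e|$ on $\sigma\cap\{e\ne0\}$ and $\phi=0$ elsewhere. The quantity to be bounded is $a(e,Z)=\varrho(\zeta Z)$. We have $\|\nabla Z\|\lesssim h^{-1/2}$, and $|\nabla^jZ|\lesssim r^{-1-j}$ at distance $r\ge Ch$ from $x$.

Let $\eta$ be a cutoff about $x$, equal to one on $B_{r_0/16}$ and supported in $B_{r_0/8}$. By (3.3), $|\varrho((\zeta-\eta)Z)|\lesssim h\mathcal N$ and $|\varrho(I(\eta Z))|\lesssim h^{1/2}\mathcal N$. The gradient of $\eta Z-I(\eta Z)$ has norm $\lesssim hr^{-3/2}$ on the dyadic shell of radius $r$, and norm $\lesssim h^{-1/2}$ on $B_{Ch}$. Summing over dyadic radii and using (4.8),

$$|a(e,\eta Z-I(\eta Z))|\lesssim h\sum_rE(r)\lesssim hM.\qquad∎$$

### 4.3. A barrier for the gap

For the rest of section 4, $(u_h,t)$ solves (3.1)–(3.2), and both $\varepsilon$ and $h/\varepsilon$ are small. Then $\mathcal N\lesssim1$.

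Let $G=g_0+(U^+-U^-)\cdot n$ be the gap of the exact local fields. In (4.2), the two sides combine to give the coefficients $\alpha=\alpha^++\alpha^-$ and $\beta=\beta^+-\beta^-$, where a foundation contributes zero. Note that $|\beta|\le\alpha/2$. We choose the unit of stress so that $\alpha=1$, which multiplies $\varepsilon$ by a fixed constant. Then

$$G=\Lambda^{-1}\hat p+\Lambda^{-2}\operatorname{div}\hat\tau+G^\sharp,\qquad \hat p=\zeta p,\quad\hat\tau=-\beta\zeta\tau,\quad|\hat\tau|\le\tfrac12\overline F\hat p.\tag{4.9}$$

The remainder $G^\sharp$ is bounded in $H^1\cap C^{1/2}$ on $D_{3r_0}$. The first two terms are potentials with kernels homogeneous of degree $-1$.

Our barrier is the smooth function

$$m=\big(k_\varepsilon*\hat p^2+\varepsilon\big)^{1/2}.$$

The form of the kernel and (3.4) give

$$m(z)\lesssim(1+|x-z|/\varepsilon)^{5/4}m(x),\qquad\|m\|_{L^2(D_{3r_0})}\lesssim\varepsilon^{1/2}.\tag{4.10}$$

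By Lemma 4.1 and $k_h\le k_\varepsilon$,

$$|g_h-\Pi_\Gamma G|\lesssim(k_h*\hat p^2)^{1/2}+h^{1/2}\lesssim m\qquad\text{on }D_{2r_0}.\tag{4.11}$$

The next lemma shows that the compliance turns this into a *small* multiple of $m$.

**Lemma 4.2.** *On $D_{3r_0/2}$ we have $\varepsilon p\lesssim m$. Moreover, there is $\theta=C(h/\varepsilon)^{1/2}$ with the following property. If a face $\sigma$ meets this disc, and either $g_h\le0$ on $\sigma$ or $G\le m$ at some point of $\sigma$, then $|G-g_h|\le\theta m$ on $\sigma$.*

*Proof.* Fix $x\in D_{7r_0/4}$, write $m=m(x)$, and let $Q_j$ be the disc of radius $j\varepsilon$ about $x$. Split the sources in (4.9) into their parts inside and outside $Q_8$. By Cauchy–Schwarz, the outer potential has second derivatives on $Q_4$ bounded by

$$C\int_{|z-x|>8\varepsilon}\hat p\,|z-x|^{-3}\lesssim m/\varepsilon^2.$$

Thus $G=\ell+G_1+G_2$ on $Q_4$, where $\ell$ is affine, $G_1$ is the inner potential, and

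$$|G_2|\lesssim m,\qquad|G_2(z)-G_2(z')|\lesssim(|z-z'|/\varepsilon)^{1/2}m.\tag{4.12}$$

We used $m\ge\varepsilon^{1/2}$ to include $G^\sharp$.

Since $\|p\|_{L^2(Q_8)}\lesssim m$, Young's convolution inequality gives $\|G_1\|_{L^4(Q_4)}\lesssim\varepsilon^{1/2}m$. By (4.11),

$$\|g_h-\Pi_\Gamma\ell\|_{L^4(Q_3)}\lesssim\varepsilon^{1/2}m.\tag{4.13}$$

As $(g_h)_-=\varepsilon p$, it follows that $\|(\Pi_\Gamma\ell)_-\|_{L^2(Q_3)}\lesssim\varepsilon m$.

For $z\in Q_2$, we have $\ell\le\ell(z)$ on a half-disc of radius $\varepsilon$ about $z$. The faces contained in that half-disc cover a fixed fraction of it, because $h\ll\varepsilon$. Hence

$$\ell\ge-Cm\qquad\text{on }Q_2.\tag{4.14}$$

By (4.13) and (4.14), $\|\varepsilon p\|_{L^4(Q_1)}\lesssim\varepsilon^{1/2}m$.

For $x$ in a slightly smaller disc, (4.10) and a covering argument give the same bound on $Q_8$. Hölder's inequality with exponents $4$ and $4/3$ now shows that $G_1$ also satisfies (4.12). Then (4.11) and (4.14) give $\varepsilon p\lesssim m$.

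Let $x$ lie in a face as in the statement. Either hypothesis implies $\ell\le Cm$ at some point of $\sigma$. With (4.14), this forces $|\nabla\ell|\lesssim m/\varepsilon$. The oscillation of $G$ on $\sigma$ is therefore $\lesssim(h/\varepsilon)^{1/2}m$.

Finally, $p\lesssim m/\varepsilon$ on $Q_1$, and $k_h\lesssim(h/\varepsilon)^{5/2}k_\varepsilon$ at distances larger than $\varepsilon$. Hence $(k_h*\hat p^2)(x)\lesssim(h/\varepsilon)^2m^2$. Since $h^{1/2}\le(h/\varepsilon)^{1/2}m$, the first inequality in (4.11) completes the proof. ∎

**Lemma 4.3.** *On $D_{r_0}$ we have $G=\psi-\varepsilon p+d$, where*

$$\|\psi\|_{H^1(D_{r_0})}\lesssim1,\qquad\|d\|_{L^2(D_{r_0})}\lesssim\theta\varepsilon^{1/2}.$$

*Proof.* We may assume $\theta\le1$. Put $\psi=(G-\theta m)_+$. By Lemma 4.2, on $D_{3r_0/2}$ we have

$$\psi=0\text{ where }p>0,\qquad|(G-\theta m)_--\varepsilon p|\le2\theta m.$$

Indeed, on the faces not covered by that lemma, both terms on the left of the second relation vanish. Thus $|d|\le3\theta m$, and (4.10) gives the bound for $d$.

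To bound $\psi$, note that $\Delta m\le\Delta(m^2)/(2m)$ and $|\Delta k_\varepsilon(z)|\lesssim\varepsilon^{-2}(1+|z|/\varepsilon)^{-9/2}$. Let $x\in D_{5r_0/4}$. For $z\in D_{3r_0/2}$, Lemma 4.2 and (4.10) give

$$\hat p(z)\lesssim\varepsilon^{-1}(1+|x-z|/\varepsilon)^{5/4}m(x).$$

The remaining $z$ contribute at most $C\varepsilon^{5/2}\|\hat p\|^2/m(x)\lesssim1$ to $\Delta(m^2)/m$. Since $9/2-5/4\ge3$, we obtain

$$\Delta m(x)\le C\int\frac{\hat p(z)}{|x-z|^3}\,dz+C.\tag{4.15}$$

Let $\eta$ be a cutoff supported in $D_{5r_0/4}$ and equal to one on $D_{r_0}$. Put $\phi=\eta^2\psi$. This is a nonnegative $H^1$ function, and both $\phi$ and $\nabla\phi$ vanish almost everywhere on $\{\hat p>0\}$. Hence $\int\hat\tau\cdot\nabla\phi=0$. The Poisson kernel of $e^{-y\Lambda}$ is $y(2\pi)^{-1}(|x|^2+y^2)^{-3/2}$, so monotone convergence gives

$$\int\hat p\,\Lambda\phi=-\lim_{y\downarrow0}\frac1y\int\hat p\,e^{-y\Lambda}\phi=-\frac1{2\pi}\iint\frac{\hat p(z)\phi(x)}{|x-z|^3}\,dz\,dx.$$

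Test $-\Delta(G-G^\sharp)=\Lambda\hat p+\operatorname{div}\hat\tau$ with $\phi$. For small $\theta$, the negative double integral absorbs $\theta$ times the first term of (4.15). We obtain

$$\|\nabla(\eta\psi)\|^2-\|\psi\nabla\eta\|^2=\int\nabla(G-\theta m)\cdot\nabla\phi\le\int\nabla G^\sharp\cdot\nabla\phi+C\int\phi.$$

Since $0\le\psi\le|G|$ and $G$ is bounded in $L^2(D_{3r_0})$, the claim follows. ∎

### 4.4. Integrability of the pressure

The next lemma requires no smallness of the tangential force. Its proof computes Laplacians of powers of harmonic functions, a device that goes back to P. Stein [23].

**Lemma 4.4.** *Let $A\ge0$, $\delta=(3+12A^2)^{-1}$ and $q=1+\delta$. Suppose that $0\le p\in L^1\cap L^2(\mathbb R^2)$, $|\tau|\le Ap$, $w\in L^2(\mathbb R^2)$, and*

$$\Lambda p+\operatorname{div}\tau=\Lambda w.$$

*Then*

$$\int p^q\le(3\|p\|_{L^1}+1)(1+\|w\|^2)^\delta.$$

*Proof.* Let $P,T,W$ be the Poisson extensions of $p,\tau,w$ to $y>0$. They are harmonic in $(x,y)$, and $\partial_yP=\operatorname{div}_xT+\partial_yW$. Put $Q=P+1$ and $\Theta=T/Q$. Below, $\nabla$ and $\Delta$ act in all three variables, and integrals are over $x$ at fixed $y$. The extensions lie in every Sobolev space $H^j(\mathbb R^2)$, which justifies the integrations by parts. Define

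$$X(y)=\frac1{q\delta}\int(Q^q-1-qP),\qquad J(y)=\int Q^q|\Theta|^2,\qquad N(y)=\int W^2.$$

Harmonicity gives $X''=\int Q^{\delta-1}|\nabla P|^2$ and $N''=2\int|\nabla W|^2$.

From $Q\Delta\Theta_i+2\nabla P\cdot\nabla\Theta_i=0$ we find

$$\Delta(Q^q|\Theta|^2)=q\delta Q^{\delta-1}|\Theta|^2|\nabla P|^2+4\delta Q^\delta\sum_i\Theta_i\nabla P\cdot\nabla\Theta_i+2Q^q|\nabla\Theta|^2.$$

The middle term is bounded in modulus by $Q^q|\nabla\Theta|^2+4\delta^2Q^{\delta-1}|\Theta|^2|\nabla P|^2$. Since $\delta\le1/3$, we have $4\delta^2\le q\delta$. Therefore $J''\ge\int Q^q|\nabla\Theta|^2$.

The equation gives a second expression for the derivatives of $X$:

$$X'=-\frac1q\int\Theta\cdot\nabla_x(Q^q)+\frac1\delta\int(Q^\delta-1)\partial_yW.$$

Differentiate in $y$, use $\partial_y^2W=-\Delta_xW$, and integrate by parts in $x$. This yields

$$X''=\int Q^\delta\big(\operatorname{div}_x\Theta\,\partial_yP-\partial_y\Theta\cdot\nabla_xP\big)+\int Q^{\delta-1}\nabla P\cdot\nabla W.$$

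By Cauchy–Schwarz and $Q\ge1$, we get $(X'')^{1/2}\le(2J'')^{1/2}+(N''/2)^{1/2}$. Hence $X''\le4J''+N''$.

The function $4J+N-X$ is thus convex. It tends to zero as $y\to\infty$, so it is nonnegative. Now $Q^q-1\ge PQ^\delta$ and $J\le A^2\int PQ^\delta$, and therefore

$$(1-4q\delta A^2)\int PQ^\delta\le q\|p\|_{L^1}+q\delta\|w\|^2.$$

Since $4q\delta A^2\le1/2$, letting $y\to0$ gives $\int p^q\le3\|p\|_{L^1}+\|w\|^2$. Apply this inequality to $(p,\tau,w)$ divided by $1+\|w\|^2$. ∎

From now on $\delta$ and $q$ are those of Lemma 4.4 with $A=(\overline F+3)/2$, and $q'=q/\delta$ is the conjugate exponent. Let $0\le\chi\le1$ be a smooth cutoff supported in $B(x_0,r_0)$ and equal to one near $x_0$.

**Theorem 4.5.** *For every $y\ge\varepsilon$,*

$$\|e^{-y\Lambda}(\chi p)\|_{L^q}\lesssim\big(1+\theta^2\varepsilon/y^2\big)^{1/q'}.\tag{4.16}$$

*Proof.* Repeat the decomposition (4.4) for the exact fields $U^\pm$ with the cutoff $\chi$. No residual occurs, so

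$$\chi G=\Lambda^{-1}(\chi p)-\beta\Lambda^{-2}\operatorname{div}(\chi\tau)+\tilde G,\qquad\|\nabla\tilde G\|_{L^2(\mathbb R^2)}\lesssim1.$$

Insert Lemma 4.3 and apply $\Lambda^2e^{-y\Lambda}$. With $P=e^{-y\Lambda}(\chi p)$ and $T=-\beta e^{-y\Lambda}(\chi\tau)$, we obtain

$$\Lambda P+\operatorname{div}(T-\varepsilon\nabla_xP)=\Lambda w,\qquad w=\Lambda e^{-y\Lambda}(\chi\psi-\tilde G+\chi d).$$

The Poisson kernel satisfies $|\nabla_xP|\le3P/(2y)$. Hence $|T-\varepsilon\nabla_xP|\le AP$ for $y\ge\varepsilon$. Lemma 4.3 gives $\|w\|\lesssim1+\theta\varepsilon^{1/2}/y$. Finally, $\|P\|_{L^1}=\int\chi p\lesssim\|\zeta t\|_{H^{-1/2}}\lesssim1$. Lemma 4.4 now gives (4.16). ∎

## 5. Convergence of the method

Consider a regular sequence of meshes with admissible reconstructions, with

$$\varepsilon\to0\quad\text{and}\quad h/\varepsilon\to0.\tag{5.1}$$

Let $(u_h,t_h)$ be any discrete solutions, where $t_h=p_hn+\tau_h$. We first exclude the concentration described in the introduction.

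**Lemma 5.1.** *Let $0\le v_h\le1$ be bounded in $H^{1/2}(\mathbb R^2)$ and tend to zero in $L^2$. Then $\int\chi p_hv_h\to0$.*

*Proof.* Put $P(y)=e^{-y\Lambda}(\chi p_h)$ and $Z(y)=e^{-y\Lambda}v_h$, and define

$$\mathcal I(y)=\int\chi p_hZ(2y)=\int P(y)Z(y).$$

Let $0<\kappa<1$. By (3.4) and $\|v_h-Z(y)\|\lesssim y^{1/2}$, we have $|\int\chi p_hv_h-\mathcal I(\kappa\varepsilon)|\lesssim\kappa^{1/2}$. Comparing Poisson kernels gives $\mathcal I(\kappa\varepsilon)\le\kappa^{-2}\mathcal I(\varepsilon)$. It therefore suffices to prove $\mathcal I(\varepsilon)\to0$.

We have $\|\partial_yZ\|_{L^\infty}\lesssim y^{-1}$ and $\|\partial_yZ\|^2\lesssim y^{-1}$. Interpolation gives $\|\partial_yZ\|_{L^{q'}}\lesssim y^{-1+1/q'}$. By Theorem 4.5, for $y\ge\varepsilon$,

$$|\mathcal I'(y)|=2\Big|\int P\,\partial_yZ\Big|\lesssim y^{-1}\big(y+\theta^2\varepsilon/y\big)^{1/q'}.$$

Integrating from $\varepsilon$ to a fixed $y_0$, and using $\|Z(2y_0)\|_{L^\infty}\lesssim\|v_h\|/y_0$, we obtain

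$$\mathcal I(\varepsilon)\lesssim\|v_h\|/y_0+y_0^{1/q'}+\theta^{2/q'}.$$

By (5.1), $\theta\to0$. Let $h\to0$ and then $y_0\to0$. ∎

**Theorem 5.2.** *Assume (5.1), and let $\overline F$ be arbitrary. The discrete problems are solvable for small $h$. Every sequence of discrete solutions has a subsequence such that*

$$u_h\to u\ \text{ in }V,\qquad u_{\mathcal T}\to u\ \text{ in }L^2(\Omega)^3,\qquad t_h\to t\ \text{ in }H^{-1/2}_{\rm loc}(\Gamma)^3,$$

*all strongly, where $(u,t)$ solves (1.1). The limit traction belongs to $L^q_{\rm loc}(\Gamma)^3$, with $q=1+\big(3+3(\overline F+3)^2\big)^{-1}$.*

*Proof.* *Compactness.* By Lemma 3.1 and (3.3), a subsequence satisfies $u_h\rightharpoonup u$ in $V$ and $t_h\rightharpoonup t$ in $H^{-1/2}_{\rm loc}$. The jumps converge strongly in $L^2(\Gamma)$. Since $|t_h|\lesssim p_h$ and $p_h\ge0$, the tractions also converge weakly as local measures, and $|\tau|\le Fp$.

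Let $h\to0$ and then $y\to0$ in (4.16). This gives $p\in L^q_{\rm loc}$, and hence $t\in L^q_{\rm loc}$. By mollification, the pairing of $t$ with a bounded, compactly supported $H^{1/2}$ function is an ordinary integral. Since $\varrho(v)\to0$ for each $v\in V$, equation (1.2) holds.

*The contact conditions.* Let $\Phi(x,g,s)$ be a bounded Lipschitz vector function, supported in a compact subset of $\Gamma$ in the variable $x$. We claim that

$$\int_\Gamma t_h\cdot\Phi(x,g_h,s_h)\to\int_\Gamma t\cdot\Phi(x,g(u),s(u)).\tag{5.2}$$

By (2.2) and (3.4), replacing $(g_h,s_h)$ by $(g(u_h),s(u_h))$ changes the left side by $O((h/\varepsilon)^{1/2})$. Replacing $u_h$ by $u$ then changes the integrand by at most $Cp_h\min(1,|[u_h-u]|)$. After localization, Lemma 5.1 shows that the integral of this quantity tends to zero. Finally, $\Phi(x,g(u),s(u))$ is a fixed bounded $H^{1/2}$ function. This proves (5.2).

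Since $\|(g_h)_-\|_\Gamma=\varepsilon\|p_h\|_\Gamma\to0$, we have $g(u)\ge0$. With $\bar s=s/\max(1,|s|)$, the discrete law implies

$$p_h\min\big((g_h)_+,1\big)=0,\qquad\tau_h\cdot\bar s_h+F_hp_h|\bar s_h|=0.$$

Multiply these identities by a test function, and use (5.2) and $F_h\to F$ uniformly. They pass to the limit, so all the contact conditions hold almost everywhere.

*Strong convergence.* Put $z=u-u^0$ and $\mathcal D=\int_\Gamma p\,(g(u^0)+F|s(u)|)$. By truncation, localization, (5.2) and weak convergence,

$$\liminf\int_\Gamma p_h\big(g(u^0)+F_h|s_h|\big)\ge\mathcal D.$$

The right side of (3.5) tends to zero by (3.3). Hence $\mathcal D<\infty$, and

$$\limsup a(u_h,u_h-u^0)\le\int_\Omega f\cdot z-\mathcal D.\tag{5.3}$$

Where $p>0$ we have $[z]\cdot n=-g(u^0)$. Since $F\ge\underline F$, it follows that $|t|\,|[z]|$ is integrable and $\int_\Gamma t\cdot[z]=-\mathcal D$.

Let $z^M$ be $z$ with each component truncated at $\pm M$, so that $|[z^M]|\le|[z]|$. Test (1.2) with $\varphi_jz^M$, and let $j\to\infty$ and then $M\to\infty$. Dominated convergence gives $a(u,z)=\int f\cdot z-\mathcal D$. With (5.3), this shows $\limsup a(u_h,u_h)\le a(u,u)$. Thus $u_h\to u$ in $V$, and $u_{\mathcal T}=\Pi u_h\to u$ in $L^2$.

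For any bounded sequence $v_h\in V$, (2.1) gives $v_h-Iv_h\rightharpoonup0$ in $V$. Hence $a(u_h,v_h-Iv_h)\to0$. Together with (2.2), (3.3) and $h^{1/2}\|t_h\|_\Gamma\to0$, this shows that $\varrho\to0$ in $V'$. The tractions therefore converge strongly in $H^{-1/2}_{\rm loc}$. ∎

## 6. Failure of convergence on special grids

A mesh can couple the normal and tangential response of a single face. Sliding then wedges that face shut, although the surrounding fault is open. We show that this effect can survive in the limit.

**Theorem 6.1.** *Let $L>0$, and let $\lambda$, $\mu$ and $F$ be constants with*

$$F>F_*:=\frac{2\sqrt{\mu(\lambda+2\mu)}}{\lambda+\mu}.$$

*After multiplying $\lambda$ and $\mu$ by a suitable common factor, there are data on the unit cube and a regular sequence of meshes, with admissible reconstructions, for which the following holds. For every choice of $0\le\varepsilon\le Lh$, there are solutions of (3.1)–(3.2), bounded in $V$, none of whose weak limit points solves (1.1). Each limit point has a positive gap on all of $\Gamma$ and carries a nonzero load there.*

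The threshold depends only on $\lambda/\mu$. It equals $\sqrt3$ for $\lambda=\mu$ and tends to zero as $\lambda/\mu\to\infty$.

*Proof.* Let $\Omega=(0,1)^3$ be clamped at $x_3=1$. Let $\Gamma=(\frac14,\frac34)^2\times\{0\}$ face a foundation, and let the rest of the boundary be free. Take $f=0$, $u^0=(1-x_3)\mathbf e_1$, and a constant $g_0>0$. Then $g(u^0)=g_0$. A face sticks with zero gap when its mean displacement is $j^0=\mathbf e_1-g_0\mathbf e_3$.

*A skew local mode.* For a unit vector $\nu=(\nu_1,0,\nu_3)$ with positive entries, put $A_\nu=\mu\,\mathrm{Id}+(\lambda+\mu)\nu\otimes\nu$. The ratio of the tangential to the normal component of $A_\nu\mathbf e_1$ is

$$\frac{\mu\nu_3^2+(\lambda+2\mu)\nu_1^2}{(\lambda+\mu)\nu_1\nu_3},$$

and its minimum is $F_*$. Fix a minimizing $\nu$, and then $g_0$ so small that $A_\nu j^0$ lies in the open friction cone $\{|\tau|<Fp\}$.

On the half-space, put $b=\partial_1\big(\eta\sin(\omega\,\nu\cdot x)\big)$, where $\eta$ is a smooth cutoff equal to one near the origin. The integrals of $b$ over the half-space and over its boundary both vanish. Its stiffness matrix is

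$$A_b=\int\mu|\nabla b|^2\mathrm{Id}+(\lambda+\mu)\nabla b\otimes\nabla b.$$

As $\omega\to\infty$, $\omega^{-4}A_b$ tends to a positive multiple of $A_\nu$. Fix $\omega$ so that $A_bj^0$ lies in the open cone. Since $b(0)>0$, there is a cube $\hat K=(0,\iota)^3$ on which $b>0$. Let $\bar b>0$ be the mean of $b$ over its bottom face.

*The meshes.* Start with cubes of side $h$ that resolve $\Gamma$, and with the reconstruction $R$ of Lemma 2.2. Select $N\simeq1/h$ cells $K_i$ along $\Gamma$, on a sublattice of spacing comparable to $h^{1/2}$. In each, choose a tetrahedron that has a triangle on $\Gamma$ and carries no bubble. Let $x_i$ be the centroid of that triangle.

For a small fixed $\gamma$, the function $b_i(x)=b((x-x_i)/(\gamma h))$ is supported in this tetrahedron. Split off the new cell $K_i'=x_i+\gamma h\hat K$ from $K_i$, and split off its bottom face $\sigma_i$ from the bottom face of $K_i$. Only finitely many local configurations occur, so the new family is regular, with constants depending on $\gamma$.

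Define $\tilde Rv=R\bar v+\sum_ic_ib_i$. Here $\bar v$ consists of the averages of $v$ over the original cells, and $c_i\in\mathbb R^3$ is chosen to give the correct mean over $K_i'$. Since $\int b_i=0$, all cell means are correct. Definition 2.1 for $\tilde R$ follows from that for $R$ by scaling.

Every field in the range of $R$ is affine on the support of $b_i$, and $b_i$ has zero integral over $\Gamma$. Hence the range of $R$ is $a$-orthogonal to the new modes.

*The linear response.* Apply a force $\gamma h\phi_i$ uniformly on each $\sigma_i$, and no other traction. Write $|\phi|_\infty=\max_i|\phi_i|$. By orthogonality, the solution of (3.1) is

$$u_h=\bar u_h+\sum_i\bar b\,b_iA_b^{-1}\phi_i,$$

where $\bar u_h$ solves the problem on the original mesh.

On the range of $R$, the applied forces are equivalent to a traction $\bar t$ that is affine on each selected triangle and zero elsewhere, with $|\bar t|\lesssim\gamma|\phi|_\infty/h$. Here and in the rest of the proof, constants are independent of $\gamma$. Summation over the sublattice gives

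$$\sup\Lambda^{-1}|\bar t|+\|\bar t\|_{L^1}+h^{1/2}\|\bar t\|+\sup(k_h*|\bar t|^2)^{1/2}\lesssim\gamma|\phi|_\infty.$$

In particular, $\|\bar u_h\|_V\lesssim\|\bar t\|_{H^{-1/2}}\lesssim\gamma|\phi|_\infty$.

Lemma 4.1 applies on the original mesh near every point of $\overline\Gamma$, since we may regard the whole bottom of the cube as a surface with prescribed traction. Combine it with (4.3), (4.4) and the fact that $\bar u_h$ is piecewise affine on $\Gamma$. We obtain

$$\sup_\Gamma|\bar u_h|\lesssim\gamma|\phi|_\infty.\tag{6.1}$$

The mean of $b_i$ over the remainder of the bottom face of $K_i$ is $O(\gamma^2)$. Thus the mean displacement is $\bar b^2A_b^{-1}\phi_i+O(\gamma|\phi|_\infty)$ on $\sigma_i$, and $O(\gamma|\phi|_\infty)$ on every other face of $\Gamma$.

*The contact law.* Suppose $\varepsilon\le\gamma^2h$. On $\sigma_i$ we then have $\varepsilon p=\varepsilon\,\phi_i\cdot n/(\gamma h\iota^2)=O(\gamma|\phi_i|)$. The conditions $g_h+\varepsilon p=0$ and $s_h=0$ on all the $\sigma_i$ form a linear system

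$$\bar b^2A_b^{-1}\phi_i+O(\gamma|\phi|_\infty)=j^0.$$

For small $\gamma$, a Neumann series gives a solution $\phi_i=\bar b^{-2}A_bj^0+O(\gamma)$, which lies in the open friction cone. On every other face, $t=0$ and $g_h\ge g_0-C\gamma>0$. Hence (3.2) holds on all faces.

*The limit.* The sum of the local modes has energy $O(N\gamma h)=O(\gamma)$ and tends to zero in $L^2$. So $u_h$ is bounded in $V$ and has the same weak limit points as $\bar u_h$. For any such limit $u$, (6.1) gives $g(u)\ge g_0-C\gamma>0$ on $\Gamma$.

If $u$ solved (1.1), its traction would vanish, and (1.2) would give $u=0$. However, the affine field $v=(1-x_3)\mathbf e_3$ lies in the range of $R$, and

$$a(\bar u_h,v)=\gamma h\sum_i\phi_i\cdot\mathbf e_3\gtrsim\gamma.$$

Thus $a(u,v)>0$, which is the total normal load on the open set $\Gamma$.

Finally, multiplying $\lambda$, $\mu$ and $t$ by $\kappa>0$ and dividing $\varepsilon$ by $\kappa$ leaves the discrete displacements unchanged. The choice $\kappa=\gamma^2/L$ covers all $\varepsilon\le Lh$. ∎

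## 7. Comments on the method

### 7.1. Choice of the compliance

The penalty stiffness is $1/\varepsilon$. Theorem 5.2 allows any stiffness that tends to infinity more slowly than $1/h$. For example, $\varepsilon=h|\log h|$ works for all materials and friction coefficients. With this choice the penetration $\varepsilon p$ is formally of first order, up to the logarithm.

Theorem 6.1 shows that some discrete solutions can be spurious. It does not say that all of them are, and in that example $u_h=0$ is also a discrete solution. Its material and meshes depend on $L$. We have not decided whether, for fixed data and a fixed mesh family, $\varepsilon=Lh$ suffices once $L$ is large enough.

### 7.2. Other discretizations

Sections 4 and 5 use the reconstruction only through the local projection $I$, the estimate (2.1) and the residual bound (3.3). They therefore apply to any conforming Galerkin space with such a projection, when the contact law is imposed as in (3.2).

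The MPSA method of [22] is not of this form, so neither theorem applies to it directly. The only mesh-scale estimate that section 4 needs beyond stability and consistency is Lemma 4.1. An analogue of that lemma would be the main step toward a convergence theorem for MPSA with friction.

### 7.3. Material assumptions

Isotropy enters through (4.2), which allows the tangential force to drop out of the estimate for the gap. The constants depend on the Lamé parameters, and we make no claim of uniformity as $\lambda\to\infty$. The exponent $q$ depends only on $\overline F$.

## 8. Concluding remarks

We have shown that a class of conservative cell-centered finite volume schemes converges for three-dimensional elasticity with Coulomb friction, on general fault networks and regular polyhedral meshes, without a bound on the friction coefficient. The normal compliance must vanish more slowly than the mesh size. This condition cannot be weakened for the class as a whole: with compliance of order $h$, or with exact face-wise contact, isolated faces can wedge and transmit load across an open fault.

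The results concern the static problem and a single step of the time-discrete problem. They give neither uniqueness nor a rate of convergence, and the limit of vanishing time step is not addressed.
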